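# The Generalized VPN Problem: a Counterexample, NP-Hardness, and an Approximation Scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** The VPN theorem says that an optimal virtual private network for symmetric hose demands routes all traffic through one hub. Olver and Shepherd conjectured an extension to the demands that are routable in a capacitated tree. It would make that problem polynomially solvable. We disprove this Generalized VPN Conjecture and show that the problem is strongly NP-hard. We also give a polynomial-time approximation scheme for all graphs and all demand trees.

## 1. Introduction

Let $G=(V,E)$ be a connected graph with edge costs $c\ge0$. Let $T$ be a tree with edge capacities $b\ge 0$ whose leaves, the *terminals*, are located at vertices of $G$. Write $T_{ij}$ for the path of $T$ between terminals $i$ and $j$. A demand $D\ge0$, indexed by unordered pairs of terminals, is *valid* if $\sum_{ij:\,f\in T_{ij}}D_{ij}\le b_f$ for every edge $f$ of $T$.

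The **generalized VPN problem** asks for a path $P_{ij}$ in $G$ for each pair of terminals, and for capacities $u$, such that every valid demand fits within $u$ when routed on these paths. The cost $\sum_e c(e)u(e)$ is to be minimized. We call the minimum OPT.

**Previous work.** When $T$ is a star, this is the symmetric VPN problem. Gupta et al. [1] showed how to find its best tree solution, and the VPN conjecture asserted that this solution is optimal. Hurkens, Keijsper and Stougie [2] proved the conjecture for rings. Grandoni, Kaibel, Oriolo and Skutella [3] gave a short proof for rings through a reduction to pyramidal routing. Goyal, Olver and Shepherd [4] used that reduction to prove the conjecture for all graphs.

Olver and Shepherd [5] introduced the problem for general $T$. A *$T$-hubbing* maps the internal nodes of $T$ to vertices of $G$. For each tree edge $f$, it buys a cable of capacity $b_f$ along a path between the images of the ends of $f$. The cheapest $T$-hubbing can be found in polynomial time.

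> **Generalized VPN Conjecture** ([5]; see [6]). Some optimal solution is a $T$-hubbing.

Olver [6] supported the conjecture by proving that hubbings based on other trees are never cheaper. Olver and Shepherd showed that the best $T$-hubbing is an 8-approximation. As we recall, this analysis was later sharpened to a factor of 2. We know of no better algorithm and no previous hardness result.

**New results.**

**Theorem 1.** *The Generalized VPN Conjecture is false, already when $T$ has depth two.*

**Theorem 2.** *The generalized VPN problem is strongly NP-hard, already when $T$ has depth three. It has no fully polynomial approximation scheme unless P = NP.*

**Theorem 3.** *For every fixed $\varepsilon>0$, the generalized VPN problem has a deterministic polynomial-time $(1+\varepsilon)$-approximation algorithm.*

By Theorem 1, the scheme must use solutions that are not hubbings. Its analysis uses compactness, so we give no explicit bound on how the exponent of the running time depends on $\varepsilon$.

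## 2. Plans

For $y\in\mathbb R_+^E$, put $c(y)=\sum_e c(e)y(e)$. An edge $e$ is *full* in $y$ if $y(e)\ge1$. We say that $y$ *connects* two vertices if a path of full edges joins them.

A *plan* assigns a vector $x_f\in\mathbb R_+^E$ to every edge $f$ of $T$. It is *feasible* if $\sum_{f\in T_{ij}}x_f$ connects $i$ and $j$ for all terminals $i,j$. Its cost is $\sum_f b_f\,c(x_f)$.

**Lemma 4.** *OPT is the minimum cost of a feasible plan. A feasible plan yields a solution of the same cost in polynomial time.*

*Proof.* Fix the paths. By LP duality, the least sufficient capacity of $e$ is
$$\min\Big\{\sum_f b_fx_f(e)\ :\ x_f(e)\ge0,\ \ \sum_{f\in T_{ij}}x_f(e)\ge1\text{ whenever }e\in P_{ij}\Big\}.$$
The minimizers form a feasible plan. Conversely, given a feasible plan, route each pair on a path of full edges and take $u=\sum_f b_fx_f$. ∎

## 3. The counterexample

Let $L=100$ and $M=1000$. Start with a vertex $o$ joined to $u_1,u_2,u_3$ by edges of cost $L$. For each of the three pairs $\{u_i,u_j\}$, create two *groups*. A group consists of a new vertex $s$, its *centre*, and four new terminals. Each of these terminals is joined to $s$ by an edge of cost $L$. Two of them are also joined to $u_i$, and the other two to $u_j$, by edges of cost 1.

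The tree $T$ has a root joined to six group nodes by edges of capacity 1. Each group node is joined to its four terminals by edges of capacity $M$.

**A cheap solution.** Route traffic within a group through its centre. This costs $24ML$. Route all other traffic in the tree formed by the unit edges and the three edges $ou_i$. The total traffic between groups is at most $6/2=3$. So capacity 3 on each $ou_i$ and capacity 1 on each unit edge suffice. Hence
$$\mathrm{OPT}\le 24ML+9L+24=2{,}400{,}924.$$

**Every $T$-hubbing costs more.** Match the two $u_i$-terminals of a group with its two $u_j$-terminals. Each matched pair has a unique shortest path, of length $2L$, and the two paths share only $s$. So the total distance from a vertex to the four terminals is $4L$ at $s$ and at least $4L+1$ elsewhere. A hubbing that maps some group node away from its centre therefore costs at least $24ML+M$.

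Now suppose all group nodes are mapped to their centres. Contract the unit edges, which can only decrease distances. The total distance to the six centres is then $12L$ from $o$, $10L$ from any $u_i$, and $10L$ from any centre. So the hubbing costs at least $24ML+10L$.

In both cases the cost is at least $2{,}401{,}000$. This proves Theorem 1. ∎

One valid demand saturates all edges of $T$ at once: put $1/80$ on pairs in different groups and $(M-\frac14)/3$ on pairs within a group. So the lower bound also holds if a hubbing is charged only for the worst-case load of the walks it induces.

## 4. NP-hardness

We reduce from the Steiner tree problem in a connected graph $H$ with unit costs and a set $R$ of $n\ge2$ required vertices. Let $\mathrm{St}$ be its optimum.

**Construction.** Choose $u\in R$ and attach a new path $u,z,v$ whose two edges cost $L_0$ each. To *attach a terminal* to a vertex means to create a new terminal vertex joined to it by an edge of cost 1. A terminal is its own *hub*.

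A *0-gadget* is a terminal attached to $v$. For $j=1,2,3$, a *$j$-gadget* has $2n$ children: $n$ new $(j-1)$-gadgets and $n$ new *plain* terminals. The plain terminals are attached

- to $u$, if $j=1$;
- to $z$, if $j=2$;
- one to each vertex of $R$, if $j=3$.

The hub of a $j$-gadget, called a $j$-hub, is a new vertex. It is joined to the hub of each child by a *spoke* of cost $L_j$.

The graph $G$ consists of $H$, the path $u,z,v$, and one 3-gadget. Call the edges of cost 1 *short* and the others *long*. Let $K$ be the number of short edges and set $L_j=(12-j)K$. Then $3L_3>2L_0+K$.

Let $C$ be the total cost of all edges and set $M_j=C^{4-j}$. The tree $T$ follows the nesting of the gadgets, with capacity $M_j$ between a $j$-gadget and each of its children. Finally, $v$ is one more terminal, joined to the root of $T$ with capacity $M_4=1$.

A subgraph *reaches* a gadget $g$ if, for every terminal of $g$, it meets the path of spokes from that terminal to the hub of $g$. If it avoids the hub of $g$, it must contain the plain children of $g$ and reach the other children.

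**Lemma 5.**

(a) *Let $p$ be a plain child and $g$ a gadget child of the same $j$-gadget. A connected subgraph that contains $p$ and reaches $g$ costs at least $2L_j+1$, unless it consists of the spokes of $p$ and $g$.*

(b) *The least cost of a connected subgraph that contains $v$ and reaches the 3-gadget is $S=2L_0+P+\mathrm{St}$, where $P$ is the number of attached terminals.*

*Proof.* Since $3L_3>2L_0+K\ge S$, we need only consider subgraphs with at most two long edges. After contracting the short edges of $G$, such a subgraph has at most three vertices.

(a) Suppose first that the subgraph contains the hub of $g$. In the contracted graph this hub is not adjacent to $p$. Their common neighbours are:

- $z$ and the 1-hubs, if $j=1$;
- $u$, $v$ and one 2-hub, if $j=2$;
- $z$, some 1-hubs and the 3-hub, if $j=3$.

So the two long edges cost at least $2L_j$, with equality only if they meet at a $j$-hub. A subgraph of cost exactly $2L_j$ has no short edge, and hence is the stated pair of spokes.

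Suppose next that it avoids the hub of $g$. If $j=2$, it contains $z,u,v$. If $j=3$, it contains $u$ and $z$. Its third vertex must then be $v$, since it reaches at least two 1-gadgets. In both cases it costs at least $2L_0$.

(b) The 3-hub is three long edges away from $v$. So the subgraph contains $u$, $v$ and a common neighbour of them. That neighbour is not a 2-hub, so the subgraph contains $z$. It therefore contains no 1-, 2- or 3-hub, and must contain every terminal. The cheapest such subgraph costs $S$, and it does reach the 3-gadget. ∎

**Normalizing a plan.** Take a feasible plan. For $j=1,2,3$ in turn, we replace the vector on each child edge of each $j$-gadget by the indicator of the corresponding spoke, without increasing the cost.

Fix a $j$-gadget whose lower levels are already normalized. Write $x_\alpha$ for the vector on the edge to its child $\alpha$, and put
$$\Delta=\sum_\alpha c(x_\alpha)-2nL_j.$$
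For a plain child $p$ and a gadget child $g$, feasibility implies that the component of $p$ among the full edges of $x_p+x_g$ reaches $g$.

If $\Delta\ge1$, make the replacement and add the all-ones vector to the tree edge above the gadget. (For $j=3$ this is the edge to $v$.) We save at least $M_j$ and pay $CM_{j+1}=M_j$.

Suppose $\Delta<1$. Every pair $(p,g)$ extends to a perfect matching between the plain children and the gadget children. So Lemma 5(a) shows that the spokes of $p$ and $g$ are full in $x_p+x_g$. Let $w$ be the sum over $\alpha$ of $x_\alpha$ with its own spoke coordinate $e_\alpha$ set to zero. Since $n\ge2$, we have $x_\alpha(e_\alpha)\ge1-w(e_\alpha)/2$, and so $\Delta\ge c(w)/2$. Make the replacement and add $w$ to the edge above the gadget. We save $M_j\Delta$ and pay $M_{j+1}c(w)\le M_j\Delta$.

In both cases the plan remains feasible. Pairs in different children are connected by spokes, and pairs leaving the gadget lose no full edge.

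After normalization, Lemma 5(b) shows that the best vector on the edge to $v$ costs exactly $S$. There are $n^{3-j}$ $j$-gadgets, so
$$\mathrm{OPT}=\sum_{j=1}^3 2n^{4-j}M_jL_j+2L_0+P+\mathrm{St}.$$
All numbers here are polynomially bounded integers. Theorem 2 follows. ∎

## 5. The approximation scheme

Tree edges of capacity zero split the instance into independent instances, and graph edges of cost zero can be contracted. So we assume $b>0$, $c>0$ and $\mathrm{OPT}>0$, and we allow terminals to share a location.

We replace $G$ by its metric closure $(V,d)$. A plan there yields a plan of the same cost in $G$ by expanding each edge into a shortest path.

The main structural fact is the following. We prove it in Section 6.

**Proposition 6 (sparsification).** *For all $h$ and $\varepsilon>0$ there is $k$ with the following property. Suppose every path of $T$ has at most $h$ edges, and $x$ is a feasible plan with $c(x_f)\le1$ for all $f$. Then there is a feasible plan of cost at most $\sum_f b_f(c(x_f)+\varepsilon)$ in which every vector has at most $k$ nonzero entries.*

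The point is that $k$ does not depend on the number of terminals.

### 5.1 Simple plans

Suppose each edge $f$ of $T$ carries a finite sequence of *packets*, which are vectors, and *cut points*, each with a location in $V$. A packet $y$ on $f$ costs $b_fc(y)$. The cut points divide $T$ into *pieces*. We view a piece as a tree whose edges are its packets and whose leaves are cut points and terminals.

This arrangement is a *$k$-simple plan* if:

- in each piece, the sum of the packets between any two leaves connects their locations;
- every path in a piece has at most $k$ packets;
- every packet has at most $k$ nonzero entries, all in $\{1/k,2/k,\dots,1\}$.

**Lemma 7.** *For every $\varepsilon\in(0,1)$ there is $k$ such that every instance has a $k$-simple plan of cost at most $(1+O(\varepsilon))\,\mathrm{OPT}$.*

*Proof.* We use a random shift, in the spirit of Baker [7]. Take a feasible plan $x$ of cost $\Lambda\le(1+\varepsilon)\mathrm{OPT}$ with all $c(x_f)>0$. Regard $f$ as a segment of length $c(x_f)$, with $x_f$ spread uniformly along it. For points $s,t$ of this metric tree, let $x[s,t]$ be the vector accumulated between them. Its cost is their distance.

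Root $T$ at a terminal. Let $v(t)$ be a leaf nearest to $t$, and put $\rho(t)=\tau+\operatorname{dist}(t,v(t))$ for a small $\tau>0$. The *level* of $t$ is the integral of $1/\rho$ from the root to $t$. Since $\rho$ is 1-Lipschitz, $\log\rho$ changes along a descending path by at most the change in level.

Fix an integer $n\ge2$ with $e^{1/n}+2/n\le1+\varepsilon$, and choose $\theta$ uniformly in $[0,n)$. *Stations* are the points with level in $\theta+\frac1n\mathbb Z$. Almost surely none is a node of $T$. Place packets as follows.

- At each station and each non-root leaf $s$, place $x[s^-,s]$. Here $s^-$ is the nearest station above $s$, or the root if there is none.
- At the root, place a zero packet.
- If the level of a station $s$ lies in $\theta+n\mathbb Z$, place three more items directly below its packet: a copy of $x[s,v(s)]$, a cut point located at $v(s)$, and a second copy of $x[s,v(s)]$.

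The packets between two leaves $s,t$ of a piece sum to at least
$$x[v(s),s]+x[s,t]+x[t,v(t)]\ \ge\ x[v(s),v(t)].$$
So they connect the two locations. A path in a piece has at most $h=2(n^2+2)$ packets, and $\rho$ varies within a piece by a factor of at most $e^{2n}$.

The expected number of stations per unit length is $n/\rho$, and that of cut points is $1/(n\rho)$. Also $c(x[s^-,s])\le e^{1/n}\rho(s)/n\le\rho(s)$ and $c(x[s,v(s)])\le\rho(s)$. Put $B=\sum_f b_f$. Summing over all packets $y$, where $y$ is placed at $s$ on $f$, we get
$$\mathbb E\sum b_f\,c(y)\le(1+\varepsilon)\Lambda+2\tau B,\qquad \mathbb E\sum b_f\,\rho(s)\le(n+1)\Lambda+2\tau B.$$

Apply Proposition 6 to each piece, scaled by its largest value of $\rho$, with error $\varepsilon e^{-2n}/(n+1)$. For small $\tau$ and some $\theta$, the resulting cost is at most $(1+3\varepsilon)\Lambda$. The support sizes are bounded in terms of $\varepsilon$ alone.

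Choose an integer $k\ge h/\varepsilon$ above this bound. Multiply all entries by $1+\varepsilon$, round down to multiples of $1/k$, and truncate at 1. An edge that was full in a sum of at most $h$ packets remains full. ∎

### 5.2 The dynamic program

**Lemma 8.** *For fixed $k$, one can find in polynomial time a feasible plan that costs no more than the cheapest $k$-simple plan.*

*Proof.* A *label* is a pair $(p,y)$ with $p\in V$ and $y\in\{0,1/k,\dots,1\}^E$. Sums of vectors are truncated at 1. The *vertices* of the label are $p$ and the ends of the edges in the support of $y$. A label is *small* if it has at most $K=2k^2+1$ vertices.

Labels $(p,y)$ and $(p',y')$ are *linked* if $y+y'$ connects $p$ to $p'$. The label $(p,y)$ *dominates* $(p',y')$ if

- $y$ connects $p$ to $p'$, and
- for each edge $e$, either $y(e)\ge y'(e)$ or $y$ connects the ends of $e$.

Domination is transitive. It also implies, for every vector $z$ and vertex $q$,
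$$y'+z\text{ connects }p'\text{ to }q\ \Longrightarrow\ y+z\text{ connects }p\text{ to }q.\tag{1}$$

A *state* is a set of at most $R$ small labels, where $R=R(k)$ is fixed below. To *weaken* a set of labels is to replace it by a state such that each old label dominates some new label.

Root $T$ at a terminal $r$ and work upwards, starting from the state $\{(i,0)\}$ at every other terminal $i$. The allowed moves are:

1. Along an edge $f$, add a packet $z$ of the form allowed in $k$-simple plans to all labels, provided they stay small. This costs $b_fc(z)$.
2. Weaken the state, at no cost.
3. At a node, merge two states by weakening their union, provided each label of one is linked to each label of the other.

The final state must be $\{(r,0)\}$. There are polynomially many states and packets. So a cheapest sequence of moves can be found by dynamic programming. We merge children one at a time and solve a shortest-path problem on states for each tree edge. By (1) and induction, summing the packets used on each edge gives a feasible plan.

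It remains to show that the moves can follow any $k$-simple plan. Treat the labels of the current states as leaves of the unprocessed part of their piece. We maintain that any two leaves, other than two labels of the same state, are linked once the packets between them are added. At the top of a piece, located at $q$ say, all labels then dominate $(q,0)$, and we weaken to $\{(q,0)\}$.

The reduction below introduces no new vertices. So every leaf, together with the packets between it and the current position, is a small label. It therefore suffices to shrink a set of more than $R$ labels while preserving its links to each small label that is linked to all its members. At least one such label exists, namely the one coming from the top of the piece.

The *projection* of a label $(p,y)$ to a subset $U$ of its vertices is $(p',y')$, defined as follows. For an edge $e$ inside $U$, set $y'(e)=1$ if $y$ connects the ends of $e$, and $y'(e)=y(e)$ otherwise. All other entries are zero. The vertex $p'$ is any vertex of $U$ that $y$ connects to $p$, and is undefined if there is none.

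Only boundedly many labels share a vertex set. By the sunflower lemma [8] and the pigeonhole principle, we can choose $R$ so that any larger set contains $K+1$ labels with two properties: their vertex sets pairwise intersect in the same set $U$, and they have the same projection to $U$.

Let $A$ be a small label linked to all of them. For one of them, $(p,y)$, no vertex outside $U$ is a vertex of $A$. Every edge of the linking path at such a vertex is full in $y$ alone. Hence $p'$ is defined. Shortcutting the excursions through these vertices shows that $A$ is linked to $(p',y')$. Replace the $K+1$ labels by $(p',y')$, which they all dominate, and repeat. ∎

Lemmas 4, 7 and 8 prove Theorem 3, given Proposition 6.

## 6. Proof of the sparsification proposition

The proof is by induction on depth. We split each subtree into a private part and a public part, and let similar siblings copy the public part of one representative. This preserves connections only approximately, so we begin with a robust notion of connection.

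Throughout, $(X,d)$ is a compact geodesic space and $B(z,r)$ is a closed ball. A *vector* is now a finitely supported nonnegative function on pairs of points of $X$, with cost $c(x)=\sum d(p,q)x(pq)$. It is *$k$-sparse* if it has at most $k$ nonzero entries. Measures are finite Borel measures, and $|\nu|$ is the total mass of $\nu$.

A measure $\nu$ *$\delta$-supplies* a curve if all but $\delta$ of the curve's arclength measure can be obtained from part of $\nu$ by moving mass a distance at most $\delta$. Such a curve has length at most $|\nu|+\delta$. Each of its subcurves is $\delta$-supplied by the mass within distance $\delta$ of that subcurve. We say that $\nu$ *$\delta$-joins* the ends of the curve.

Given a finite set $Q\subset X$ and measures $\nu_1,\dots,\nu_m$, vectors $x_1,\dots,x_m$ *realize the $\delta$-joins on $Q$* if the following holds. For all $p,q\in Q$ and all nonzero $w\in\{0,1,2\}^m$, if $w\cdot\nu=\sum w_f\nu_f$ $\delta$-joins $p$ to $q$, then $w\cdot x$ connects $p$ to $q$.

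### 6.1 Making boundedly many joins exact

**Lemma 9.** *For all $m$ and $\varepsilon>0$ there are $\delta>0$ and $k$ with the following property. If $\operatorname{diam}X$, $|Q|$ and $|\nu_1|,\dots,|\nu_m|$ are all at most $m$, then the $\delta$-joins on $Q$ are realized by $k$-sparse vectors with $c(x_f)\le|\nu_f|+\varepsilon$ for all $f$.*

*Proof.* Suppose that for every $n$ there is a counterexample in a space $X_n$, with $\delta=1/n$ and $k=n$. We pass to subsequences freely. After numbering the points of $Q$, we may assume that the set of joined triples $(p,q,w)$ is the same for all $n$.

*Passing to a limit.* Choose a supplied curve for each triple, parametrized at constant speed on its own copy of $[0,1]$. Let $I$ be the disjoint union of these intervals. The lengths are bounded. So by Arzelà–Ascoli we may assume that they converge and that the induced pseudometrics on $I$ converge uniformly. The metric quotient $X_\infty$ of the limit is a finite union of Lipschitz curves. Its one-dimensional Hausdorff measure $\mathcal H$ is finite.

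In $X_n$, move the mass of each $\nu_f$ to nearest points on the curves, and regard the result as a measure on $I$. This at most doubles the distances travelled in supplying the curves. Take weak limits of these measures and of the supplying couplings, and push them to $X_\infty$. We obtain measures $\mu_f$ with $|\mu_f|=\lim|\nu_f|$.

The limiting couplings lose no mass and move it distance zero. So if $\gamma$ is the limit curve of $(p,q,w)$ and $\ell$ is the limit of the lengths, then
$$w\cdot\mu\ \ge\ \gamma_*(\ell\,dt)\ \ge\ \mathcal H|_\gamma .$$
The second inequality holds because $\gamma$ is $\ell$-Lipschitz. Let $\theta_f$ be the density of the absolutely continuous part of $\mu_f$ with respect to $\mathcal H$. Then $w\cdot\theta\ge1$ almost everywhere on $\gamma$.

*Building a finite graph.* We construct a finite topological graph $\Gamma\subset X_\infty$ that contains a path for each triple. Start with the endpoints. For the next triple with distinct endpoints, choose an arc $\alpha\subset\gamma$ between them. The compact set $\alpha\cap\Gamma$ has a relatively open neighbourhood $U$ in $\Gamma$ that has finitely many components and has $\mathcal H(U\setminus\alpha)$ as small as we wish.

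Follow $\alpha$. Whenever we reach $\Gamma$, travel within the current component of $U$ to the last point of $\alpha$ in that component. Then continue along $\alpha$ to its next point in $\Gamma$. These points exist because the components divide $\alpha\cap\Gamma$ into finitely many disjoint compact sets. This adds finitely many arcs to $\Gamma$ and gives a path in $\alpha\cup U$.

Raise every $\theta_f$ to at least 1 on all the sets $U\setminus\alpha$. We can arrange that this adds at most $\varepsilon/2$ to its integral. Since $w\ne0$, we now have $w\cdot\theta\ge1$ almost everywhere on the path of each triple. On each edge of $\Gamma$, let $x_f$ be the average of $\theta_f$.

*Returning to $X_n$.* Replace each vertex of $\Gamma$ by a corresponding point of $X_n$. An edge $e$ becomes a pair at distance at most $\mathcal H(e)+o(1)$. In every $x_f$, also give value 1 to the pairs, of length $o(1)$, that join each point of $Q$ to the representative of its limit. The vectors now realize all the joins. Their support sizes are bounded independently of $n$, and their costs are at most $|\nu_f|+\varepsilon/2+o(1)$. For large $n$ this is a contradiction. ∎

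### 6.2 An approximate set-pair lemma

A *probe* $A=(p,Q,J,\nu)$ consists of a finite set $Q\subset X$ of *marks*, a *start* $p\in Q$, a set $J$ of pairs of marks called *free jumps*, and a measure $\nu$. Its *size* is $\max(|Q|,|\nu|)$. We write $A+\pi$ for the same probe with measure $\nu+\pi$.

Two probes are *$\delta$-linked* if their starts are connected by a chain of their marks in which each step is a free jump of either probe, or is $\delta$-joined by the sum of their measures.

The next lemma is a metric analogue of Bollobás's set-pair theorem [9].

**Lemma 10.** *For all $M$ and $\delta'>0$ there are $\delta>0$ and $R$ with the following property. Let $\operatorname{diam}X\le M$, and let $A_1,\dots,A_R,B_1,\dots,B_R$ be probes of size at most $M$. If $A_i$ is $\delta$-linked to $B_j$ whenever $i<j$, then some $A_i$ is $\delta'$-linked to $B_i$.*

*Proof.* Implicit constants depend only on $M$.

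*Discretization.* For each measure $\nu$, choose a maximal set $S$ of points $z$ with $\nu(B(z,2\delta))\ge\delta^2$ that are pairwise more than $4\delta$ apart. Then $|S|\le M/\delta^2$. Move the mass within $6\delta$ of $S$ to nearest points of $S$ and delete the rest. Round the resulting atoms down to multiples of $\delta^3$.

A curve used in a link is covered by $O(1/\delta)$ balls of radius $\delta$. Each concentric ball of radius $2\delta$ contains at most $\delta^2$ deleted mass. Rounding loses $O(\delta)$ in total. So the discretized measures $C\delta$-supply the curve, for some $C=C(M)$. Conversely, undoing the discretization adds at most $6\delta$ to a supply tolerance.

*Ramsey step.* Number the *sites* of each probe, meaning its atoms and marks. By the pigeonhole principle, we may assume that all $A_i$ have the same numbered marks, start, jumps and atom masses. We may also assume that their internal distances agree up to $\delta$.

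Colour a pair $i<j$ by the set of $(u,v)$ for which site $A_i[u]$ is within $6C\delta$ of site $B_j[v]$. For large $R$ there is a monochromatic triangle, which we renumber $1<2<3$. If $A_1[u]$ is within $6C\delta$ of $B_2[v]$, then both $A_1[u]$ and $A_2[u]$ are within $6C\delta$ of $B_3[v]$. In that case
$$d(A_1[u],A_2[u])\le12C\delta.\tag{2}$$

*Transfer.* Let $\psi$ send each site $A_1[u]$ to $A_2[u]$ and fix the sites of $B_2$. Let $\gamma$ be a curve in the link between $A_1$ and $B_2$, parametrized by arclength. Every point of $\gamma$ is within $3C\delta$ of a site. If sites $z,z'$ are within $3C\delta$ of $\gamma(t),\gamma(t')$ respectively, then
$$d(\psi z,\psi z')\le|t-t'|+O(\delta).\tag{3}$$
This is clear if they belong to the same probe. Otherwise, by connectedness, some point of $\gamma$ between $t$ and $t'$ is within $3C\delta$ of a site of each probe. Applying (2) there gives (3).

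Divide $\gamma$ into $O(\delta^{-1/2})$ parts of length at most $\sqrt\delta$. Choose a site near each division point, taking the given marks at the two ends. Join the $\psi$-images of consecutive sites by geodesics. By (3), each new part is at most $O(\delta)$ longer than the old one. Also by (3), the images of the atoms that supplied the old part are within $O(\sqrt\delta)$ of every point of the new part.

So $A_2$ and $B_2$ together $O(\sqrt\delta)$-supply the new curve. Since $\psi$ preserves starts and jumps, $A_2$ is $O(\sqrt\delta)$-linked to $B_2$. It remains to take $\delta$ small. ∎

### 6.3 Private and public parts

An *object* $a$ of size $m$ consists of:

- a set $Q$ of at most $m$ marks;
- at most $m$ measures $\nu_1,\nu_2,\dots$, each of mass at most $m$;
- between 1 and $m$ *clients* $(p,J,I)$, where $p\in Q$, $J$ is a set of pairs of marks, and $I$ is a set of measure indices containing 1.

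We identify a client with the probe $(p,Q,J,\sum_{f\in I}\nu_f)$.

Fix $\eta\in(0,1)$ and put
$$\xi=\frac{\eta}{6(m+5)},\qquad \rho=\frac{\xi}{100}\,5^{-\lceil3m^2/\xi\rceil}.$$
Let $\nu^*$ be $2\sum_f\nu_f$ plus a unit atom at each mark, so that $|\nu^*|\le3m^2$. A point $z$ is *heavy* if $\nu^*(B(z,2\rho))\ge\rho/2$. In particular, marks are heavy.

Fix a maximal set $C_a$ of heavy points that are pairwise more than $4\rho$ apart. Then $|C_a|\le6m^2/\rho$, and every heavy point is within $4\rho$ of $C_a$.

Now suppose we are given a nonempty finite set $N\subset X$ and positive tolerances satisfying $14\delta_0\le\delta_1$ and $14\delta_1\le\delta_2\le\rho$. Call $d(z,N)$ the *height* of $z$. Among the values $r=100\rho\cdot5^i\le\xi$ with $i\ge0$, choose one for which the shell $Y=\{z:r\le d(z,N)<5r\}$ has $\nu^*(Y)\le\xi$. This shell contains no mark. Define
$$Z=\{z: d(z,C_a)\le5\rho,\ d(z,N)\ge r\},\qquad Z_a^+=\{z: d(z,C_a)\le8\rho,\ d(z,N)\ge100\rho\}.$$
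We call $Z_a^+$ the *zone* of $a$.

**Connectors.** For $\tau\in\{2\delta_0,2\delta_1\}$, a *$\tau$-crossing* is a curve that runs from height $2r$ to height $4r$, stays between these heights, and is $\tau$-supplied by $\nu^*$. It uses at least $r$ mass from $Y$. So a maximal family of $\tau$-crossings at pairwise distance more than $2\tau$ has at most $\xi/r$ members. Choose such a family for each of the two values of $\tau$.

Let $\sigma$ be $\nu^*|_Y$ plus the arclength measures of shortest paths to $N$ from

- the low end of each chosen crossing, and
- each mark of height less than $r$.

Then $|\sigma|\le(m+5)\xi$. Every $\tau$-crossing comes within $2\tau$ of a chosen one. It therefore contains a point, its *breakpoint*, that $\sigma$ $3\tau$-joins to a point of $N$.

Define the public and private measures by
$$\nu_f^{\rm pub}=\nu_f|_{X\setminus Z}+3\sigma,\qquad \nu_f^{\rm pri}=\nu_f|_Z+3\sigma.$$
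They satisfy
$$|\nu_f^{\rm pub}|+|\nu_f^{\rm pri}|\le|\nu_f|+\eta.\tag{4}$$

**Lemma 11.** *Let $\ell\in\{0,1\}$, and let $w\ne0$ have entries in $\{0,1,2\}$. Let $\mu$ be a measure with $\mu(Z_a^+)\le\delta_0$, and let $Q'$ be a finite set disjoint from $Z_a^+$. Suppose $w\cdot\nu+\mu$ $\delta_\ell$-joins two points of $Q\cup Q'$. Then they are connected by a chain of steps of two kinds:*

- *private steps, which are $14\delta_\ell$-joins by $w\cdot\nu^{\rm pri}$ between points of $Q\cup N$;*
- *public steps, which are $14\delta_\ell$-joins by $w\cdot\nu^{\rm pub}+\mu$ between points of $Q'\cup N$.*

*Proof.* Delete the mass of $\mu$ in the zone. The joining curve $\gamma$ is still $\tau$-supplied, with $\tau=2\delta_\ell$.

We claim that every point $z$ of $\gamma$ with $d(z,C_a)\le6\rho$ and height at least $2r$ is heavy. Indeed, $B(z,2\rho)$ lies in the zone. If $\gamma$ is shorter than $\rho$, this ball contains an end of $\gamma$, which must be a mark of $a$. Otherwise a subcurve of length $\rho$ through $z$ draws at least $\rho-\tau$ mass of $w\cdot\nu\le\nu^*$ from the ball. This proves the claim, and so $d(z,C_a)\le4\rho$ for every such $z$.

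Call a point *deep* if it is within $6\rho$ of $C_a$ and has height greater than $4r$. Consider the finitely many maximal subcurves of height at least $2r$ that contain a deep point. By the claim and continuity, each of them stays within $4\rho$ of $C_a$. It is therefore supplied by $(w\cdot\nu)|_Z$ alone. At each of its ends, it either stops at a mark of $a$ or finishes with a $\tau$-crossing.

Cut $\gamma$ at the breakpoints of these crossings. The parts containing deep points are supplied by $(w\cdot\nu)|_Z$ and end at breakpoints or marks of $a$. They will be the private steps.

The other parts contain no deep point, so they draw no mass from $Z\setminus Y$. Hence they are supplied by $(w\cdot\nu)|_{X\setminus Z}+\sigma+\mu$. They will be the public steps. A mark of $a$ at the end of such a part is heavy, is not deep, and is not in $Y$. So it has height less than $r$. Extend the part from this mark to $N$ along its path in $\sigma$, and return to the mark by an extra private step.

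Finally, at each breakpoint extend both adjacent parts to the same point of $N$, using $\sigma$. Each part uses at most three copies of $\sigma$ and has tolerance at most $7\tau=14\delta_\ell$. ∎

For a client $A=(p,J,I)$, form the graph on $Q\cup N$ whose edges are $J$ and the pairs that are $\delta_2$-joined by $\sum_{f\in I}\nu_f^{\rm pri}$. Let $J^\circ$ consist of the pairs of points of $N$ that lie in a common component. Choose $p^\circ\in N$ in the component of $p$. The *reduced client* is the probe
$$A^\circ=\Big(p^\circ,\,N,\,J^\circ,\,\sum_{f\in I}\nu_f^{\rm pub}\Big).$$
It is undefined if no such $p^\circ$ exists.

A probe *avoids* $a$ if it has no mark and at most $\delta_0$ mass in the zone of $a$. Applying Lemma 11 to each join in a link gives the following.

**Corollary 12.** *Let $\ell\in\{0,1\}$. If $A$ is $\delta_\ell$-linked to a probe $B$ that avoids $a$, then $A^\circ$ is defined and is $14\delta_\ell$-linked to $B$.*

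### 6.4 The induction

A *system* of depth $h$ and size $m$ lives in a space with $\operatorname{diam}X\le m$. It is a rooted tree with all leaves at depth $h$ and a weight $b_v>0$ on each non-root node. Each leaf carries an object of size $m$. Each other node $v$ carries a measure $\nu_v$ of mass at most $m$. For a leaf $v$, we write $\nu_v$ for the first measure of its object. One should picture $\nu_v$ on the edge above $v$.

For leaves $a,a'$, let $\pi(a,a')$ be the sum of $\nu_v$ over the non-leaf nodes $v$ on the path between them, excluding their lowest common ancestor. The system is *$\delta$-feasible* if $A+\pi(a,a')$ is $\delta$-linked to $A'$ for all clients $A$ of $a$ and $A'$ of $a'$. This includes the case $a=a'$.

A *$\delta$-realization* replaces each measure by a vector so that:

- **(R1)** for each such pair $A,A'$, the corresponding sum of vectors, together with the free jumps of $A$ and $A'$, connects their starts;
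- **(R2)** the vectors of each object realize the $\delta$-joins on its marks.

**Lemma 13.** *For all $h,m$ and $\varepsilon\in(0,1)$ there are $\delta>0$ and $k$ such that every $\delta$-feasible system of depth $h$ and size $m$ has a $\delta$-realization by $k$-sparse vectors satisfying:*

- **(C1)** *$c(x_f)\le|\nu_f|+\varepsilon$ for every measure of an object other than its first;*
- **(C2)** *$\sum_v b_v\,c(x_v)\le\sum_v b_v(|\nu_v|+\varepsilon)$, summing over the non-root nodes.*

*Proof.* For $h=0$ this is Lemma 9, since (R2) then implies (R1). Let $h\ge1$. Put $\eta=\varepsilon/5$ and $\beta=\eta/(8m^2)$, and define $\rho$ and the sets $C_a$ as in Section 6.3. Call the nodes at depth $h-1$ *parents*. Each parent $s$ will receive a set $N_s$, which we use to split its children as in Section 6.3.

**Step 1: constants.** Suppose that each $N_s$ is a union of at most $n$ sets $C_a$. The *type* of a child of $s$ records:

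- the masses $|\nu_f^{\rm pub}|$, rounded down to multiples of $\eta$;
- the data $(p^\circ,J^\circ,I)$ of its reduced clients;
- the triples $(u,v,w)$, with $u,v\in N_s$, for which $w\cdot\nu^{\rm pub}$ $\delta_2$-joins $u$ to $v$.

The number of types is bounded in terms of $m,\eta,n$, *independently of the tolerances*.

We can therefore choose $M=M(n)$ large enough that an object of size $M$ can hold $N_s$, $\nu_s$, and the public measures and reduced clients of one child of each type. We also require $M\ge m+6m^2n/\rho$ and $M\ge m(m+1)+2hm$. Then all probes used below have size at most $M$.

Choose $\delta_2\le\rho$ small enough for Lemma 9 and for the induction hypothesis at depth $h-1$, both with parameters $M,\eta$. Then choose $\delta_1$, $\delta_0$ and $R\ge2$ so that, for $\ell=0,1$, we have $14\delta_\ell\le\delta_{\ell+1}$ and Lemma 10 leads from tolerance $14\delta_\ell$ to $\delta_{\ell+1}$.

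Step 3 will choose $n$ from a finite list that does not depend on the system. Let $\delta$ be the least value of $\delta_0$ over that list.

**Step 2: good children.** A child $a$ of $s$ is *good* if all its reduced clients are defined and, for $\ell=0,1$, the following holds:

> Every probe of size at most $M$ that is $\delta_\ell$-linked to all clients of all children of $s$ is $\delta_{\ell+1}$-linked to all reduced clients of $a$.

Otherwise $a$ is *bad*. By feasibility, any client of a child of $s$ satisfies the hypothesis of this condition. By Corollary 12, a child with an empty zone is good.

*Claim. There is $R^*=R^*(n)$ such that at most $R^*$ bad children of $s$ can have pairwise disjoint zones.*

Let $a_1,a_2,\dots$ be such children. Each $a_i$ has an index $\ell$, a client $A_i$ and a witness probe $B_i$. The witness is $\delta_\ell$-linked to all clients below $s$, while $A_i^\circ$ is undefined or is not $\delta_{\ell+1}$-linked to $B_i$.

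A witness fails to avoid at most $M+M/\delta_0$ of these children. A large digraph of bounded outdegree has a large independent set. So if there are sufficiently many children, we can find $R$ of them, with the same $\ell$, such that $B_j$ avoids $a_i$ whenever $i\ne j$. By Corollary 12, each $A_i^\circ$ is then defined and is $14\delta_\ell$-linked to $B_j$ for all $j\ne i$. This contradicts Lemma 10 and proves the claim.

**Step 3: choosing $N_s$.** We use a stabilization argument like the one in the strong regularity lemma [10]. Define $n_1=1$ and $n_{t+1}=n_t+\lceil R^*(n_t)/\beta\rceil$. For each parent $s$, sample its children independently with replacement, with probabilities proportional to their weights. Let $N_s(n)$ be the union of the sets $C_a$ over the first $n$ samples.

Independently choose a leaf $a$ with probability proportional to its weight, and let $s$ be its parent. Let $\kappa(n)$ be the number of points of $C_a$ within $16\rho$ of $N_s(n)$. This integer is nondecreasing in $n$ and is at most $6m^2/\rho$. So for some $t\le\lceil6m^2/(\rho\beta)\rceil$,
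$$\Pr[\kappa(n_{t+1})>\kappa(n_t)]\le\beta.$$
Fix the first $n_t$ samples at all parents so that this inequality holds conditionally. Take $n=n_t$ and $N_s=N_s(n_t)$.

Consider the list consisting of $a$ and the next $n_{t+1}-n_t$ samples at $s$. Call an entry *isolated* if its zone is disjoint from the zones of all other entries. If the zone of $a$ meets that of another entry $a'$, then some point of $C_a$ is within $16\rho$ of $C_{a'}$ and at least $92\rho$ from $N_s$. In that case $\kappa$ increases. So $a$ is isolated with probability at least $1-\beta$.

Given $s$, the entries of the list are independent and identically distributed. At most $R^*$ of them are both isolated and bad. Hence $a$ is isolated and bad with probability at most $\beta$.

It follows that **bad leaves carry at most a $2\beta$ fraction of the total leaf weight**. Also, every parent has a good child, because its first sample has an empty zone.

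**Step 4: a shallower system.** Let $A,A'$ be clients of good leaves $a,a'$ with parents $s,s'$. We allow $s=s'$ and $a=a'$. The measure $\pi=\pi(a,a')$ depends only on $s$ and $s'$.

For any client $B$ below $s'$, the probe $B+\pi$ is $\delta_0$-linked to all clients below $s$. Since $a$ is good, it is $\delta_1$-linked to $A^\circ$. Thus $A^\circ+\pi$ is $\delta_1$-linked to all clients below $s'$. Since $a'$ is good,
$$A^\circ+\pi\ \text{ is $\delta_2$-linked to }\ A'^{\circ}.\tag{5}$$

At each parent $s$, choose one good *representative* of each type that occurs among its good children. Replace $s$ and its children by a single object:

- its marks are $N_s$;
- its first measure is $\nu_s$, and its other measures are the public measures of the representatives;
- its clients are the reduced clients of the representatives, with $\nu_s$ added.

By (5), the result is a $\delta_2$-feasible system of depth $h-1$ and size $M$. Realize it by induction, with error $\eta$.

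**Step 5: restoring the good leaves.** For each good leaf $a$ with parent $s$, use Lemma 9 to realize the $\delta_2$-joins of its private measures on $Q\cup N_s$, with error $\eta$. Let $x_f$ be the resulting private vector plus the vector assigned to the $f$-th public measure of the representative of $a$. By (4) and the definition of types,
$$c(x_f)\le(|\nu_f^{\rm pri}|+\eta)+(|\nu_f^{\rm pub}|+2\eta)\le|\nu_f|+4\eta.$$

To check (R2), decompose a $\delta$-join by Lemma 11, with $\mu=0$ and $Q'=\emptyset$. The private vectors realize the private steps. The public steps are also $\delta_2$-joins of the representative, because it has the same type. So (R2) for the shallower system realizes them.

To check (R1) for clients of two good leaves, consider the corresponding reduced clients of their representatives. We claim that their starts are connected by the public vectors, the vectors replacing $\pi$, and the two jump sets $J^\circ$.

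- If $s\ne s'$, this is (R1) for the shallower system.
- If $s=s'$, it follows from (5), with $\pi=0$, and from (R2) for the shallower system. The coefficient 2 is needed here when the representatives coincide.

Finally, each client's own private vectors and jumps $J$ connect $p$ to $p^\circ$, and they connect every pair in $J^\circ$. This gives (R1).

**Step 6: restoring the bad leaves.** For a bad leaf $a$, obtain (R2) directly from Lemma 9, with error $\eta$. Choose a client $A_0$ of a good sibling $a_0$. To the first vector of $a$, add all the vectors of $A_0$, and add a spanning tree of value 1 on the marks of $a$ and $a_0$. The extra cost is at most $m(m+1)+2m^2\le4m^2$.

Every client of $a$ can now reach the start of $A_0$, make its jumps and use its vectors. So (R1) for all pairs follows from (R1) for good pairs.

Only first vectors pay this extra cost, so (C1) holds. The weighted extra cost is at most $2\beta\cdot4m^2=\eta$ times the total leaf weight. Together with Step 5 and the induction hypothesis, this gives (C2). All support sizes are bounded in terms of $h,m,\varepsilon$, because $n$ comes from a finite list that depends only on these parameters. ∎

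### 6.5 Proof of Proposition 6

If $T$ is a single edge, use the direct edge between the two locations. Otherwise choose a path of full edges for each pair of terminals. Each has length at most $h$. Delete the vertices that lie on none of these paths, so that $\operatorname{diam}V\le2h$.

Let $X$ be the complete graph on $V$, with each edge $uv$ regarded as a segment of length $d(u,v)$. Then $\operatorname{diam}X\le4h$. Let $\nu_f$ have density $x_f(e)$ on each segment $e$, so that $|\nu_f|\le c(x_f)$.

Root $T$ at an internal node, and subdivide leaf edges until all leaves have depth $h$. A new edge receives the zero measure and the weight of the edge it subdivides. This multiplies the total weight by at most $h$. Give each leaf an object with one mark at its location, the measure of its edge, and one client without jumps. The root receives the zero measure.

This is a $0$-feasible system of size $4h$. Apply Lemma 13 with error $\varepsilon/h$ (we may assume $\varepsilon<1$), and add up the vectors on each subdivided edge. We obtain a feasible plan of the required cost and of bounded support, except that its pairs are pairs of points of $X$.

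For each such pair, fix a geodesic that meets the interiors of at most three segments. Spread each vector along these geodesics, and then replace its density on each segment by the average over that segment. This preserves costs and at most triples the support sizes.

A chain of full pairs between two terminals gives a union of geodesics. This union contains a path between the terminals that consists of whole segments. On those segments the summed density is at least 1 everywhere, so its average is at least 1 as well. The plan on $V$ is therefore feasible. This proves Proposition 6 and completes the proof of Theorem 3. ∎
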